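\documentclass[a4paper,11pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsfonts,amssymb,mathrsfs}
\usepackage[bookmarks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf R}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\HH}{\mathbf H}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\SO}{\mathbf{SO}}
\newcommand{\SP}{\mathbf{Sp}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\SN}{\mathscr N}
\newcommand{\hh}{{\rm H}}
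\newcommand{\hb}{{\rm H}_{\rm b}}
\newcommand{\se}{\subseteq}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\srk}{srk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Is}{Is}

\begin{document}
\title[Geodesic simplices and bounded classes]{On the volume of geodesic simplices in symmetric spaces\\ and the bounded classes of arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of growth of the volume of geodesic simplices, in every dimension and in every symmetric space of non-compact type. In particular, top-dimensional geodesic simplices have uniformly bounded volume. As an application, a cohomology class of an arithmetic locally symmetric space, of degree above the splitting rank, is bounded if and only if it has a compactly supported representative. For lattices in split groups of rank two, such as $\SP_4(\ZZ)$, the bounded classes are determined in all degrees.
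\end{abstract}
\maketitle

\section{Introduction and statement of the results}
\subsection{Motivation}
Let $X$ be a symmetric space of non-compact type and of rank $r$. Any points $x_0,\ldots,x_k\in X$ span a \emph{geodesic simplex}, defined inductively as the geodesic cone with apex $x_k$ over the simplex spanned by $x_0,\ldots,x_{k-1}$. This paper answers the question of how large its volume can be.

In rank one, the volume is uniformly bounded as soon as $k\geq 2$; see W.~Thurston~\cite{Thurston}, Haagerup--Munkholm~\cite{HM} and Inoue--Yano~\cite{IY}. This fact underlies the positivity of the simplicial volume in negative curvature~\cite{Gromov}. Its proof compares the volume of a cone with that of its base, and reduces everything to triangles. In higher rank, triangles have unbounded area and the induction cannot start. The problem arises already in J.~Dupont's study~\cite{Dupont} of the integrals of invariant forms over geodesic simplices. We know of no published volume bound for irreducible spaces of higher rank, even when $k=\dim X$.

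\smallskip

The difficulty has been circumvented by using other simplices. R.~Savage~\cite{Savage} and M.~Bucher-Karlsson~\cite{BucherSL3} consider affine simplices of positive definite matrices. Lafont--Schmidt~\cite{LS} use barycentric simplices, relying on Besson--Courtois--Gallot~\cite{BCG} and on the estimates of Connell--Farb~\cite{CF}. The barycentric method was extended below the top dimension by Lafont--Wang~\cite{LW} and by S.~Wang~\cite{Wang}. The latter bounds the volume of barycentric $k$-simplices for $k\geq\srk(X)+2$, provided that $X$ has no factor in a short list of small spaces. Here the \emph{splitting rank} $\srk(X)$ is the largest dimension of a totally geodesic subspace of the form $\RR\times Y$. For consequences concerning homological norms, see Connell--Wang~\cite{CW}.

We shall see that the geodesic simplices themselves have bounded volume in a larger range, with no exceptions on $X$, and that this range is optimal.

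\subsection{Geodesic simplices}
The volume of a simplex is always counted with multiplicity and without signs. We first state the top-dimensional case, which needs no further notation.

\begin{theorem}\label{thm:top}
In any symmetric space $X$ of non-compact type, the geodesic simplices of dimension $\dim X$ have uniformly bounded volume.
\end{theorem}

For $0\leq m\leq r$, let $\srk_m(X)$ be the largest dimension of a totally geodesic subspace isometric to a product $\RR^m\times Y$, as in~\cite{Wang}. This number is non-increasing in $m$; we have $\srk_0(X)=\dim X$ and $\srk_1(X)=\srk(X)$. For $1\leq k\leq \dim X$, define
$$e(k)\ =\ \max\big\{\,m\leq\min(k,r)\ :\ \srk_m(X)\geq k\,\big\}.$$
Let $V_k(D)$ be the supremum of the volumes of the geodesic $k$-simplices whose vertices are at mutual distance at most $D$.

\begin{theorem}\label{thm:main}
There is a constant $C=C(X)$ such that
$$C^{-1}D^{e(k)}\ \leq\ V_k(D)\ \leq\ C\,D^{e(k)}\kern1cm\text{for all $D\geq1$ and $1\leq k\leq\dim X$.}$$
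In particular, geodesic $k$-simplices have uniformly bounded volume if and only if $k>\srk(X)$.
\end{theorem}

\noindent
Since $X$ has no Euclidean factor, $\srk(X)<\dim X$. Thus Theorem~\ref{thm:top} is a special case.

\begin{example}
One has always $e(k)=k$ for $k\leq r$. For a product of $r$ hyperbolic planes, $e(k)=\min(k,2r-k)$. For $\SL_n(\RR)/\SO(n)$, one has $\srk_m=\binom{n-m+1}{2}+m-1$; the volume is bounded exactly when $k>\binom n2$.
\end{example}

\subsection{Locally symmetric spaces}
Homology and cohomology are taken with real coefficients. A cohomology class of a manifold $M$ is \emph{bounded} if it lies in the image of the comparison map $\hb^k(M)\to\hh^k(M)$. For $z\in\hh_k(M)$, we write $\|z\|_1$ for Gromov's $\ell^1$-semi-norm. We write $\vol(z)$ for the infimum of $\sum|a_i|\vol(\sigma_i)$ over all Lipschitz cycles $\sum a_i\sigma_i$ representing $z$. The next statement requires neither finite volume nor a bound on the injectivity radius.

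\begin{corollary}\label{cor:norms}
There is a constant $C=C(X)$ such that the following holds for every complete manifold $M$ with universal cover $X$ and every $k>\srk(X)$.
\begin{itemize}
\item[(i)] $C^{-1}\vol(z)\leq\|z\|_1\leq C\vol(z)$ for all $z\in\hh_k(M)$.
\item[(ii)] A class in $\hh^k(M)$ is bounded if and only if it is represented by a bounded closed differential form.
\end{itemize}
\end{corollary}

\noindent
For every $X$, both assertions fail in degree $\srk(X)$; see Example~\ref{ex:sharp}.

\subsection{Lattices}
When $M$ has cusps, not every class of high degree is bounded. Recall that a class is called \emph{interior} if it has a compactly supported representative.

\begin{theorem}\label{thm:lattice}
Let $\Gamma<\Is(X)$ be a torsion-free irreducible lattice, $M=\Gamma\backslash X$ and $k>\srk(X)$. A class in $\hh^k(M)$ is bounded if and only if it is interior.

Dually, a class in $\hh_k(M)$ has zero $\ell^1$-semi-norm if and only if it can be represented outside any given compact set.
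\end{theorem}

In low degrees, a theorem of N.~Monod~\cite{Monod} shows that bounded classes are \emph{invariant}, that is, represented by $\Is(X)^\circ$-invariant forms. For some spaces the two ranges meet, and we obtain a complete answer.

\begin{corollary}\label{cor:ranktwo}
Let $X$ be the symmetric space of $\SL_3(\RR)$, of $\SP_4(\RR)$ or of the split group $\mathbf G_2$, or a product of hyperbolic planes. Let $\Gamma<\Is(X)^\circ$ be a torsion-free irreducible lattice. The bounded classes in $\hh^k(\Gamma\backslash X)$ are exactly the invariant classes if $k<2r$, and exactly the interior classes if $k\geq2r$.
\end{corollary}

\noindent
For instance, let $\Gamma$ be torsion-free and of finite index in $\SP_4(\ZZ)$; its cohomological dimension is four. Its bounded classes of positive degree are the multiples of the K\"ahler class and the interior classes of degree four.

\subsection{Comments on the proofs}
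We do not estimate any Jacobian pointwise. Instead, we describe a region containing the simplex. A geodesic simplex stays at bounded distance from a bounded number of maximal flats (Section~\ref{sec:flats}). Near one of these flats, a point has a coordinate $Z$ along the flat and a transverse coordinate $Y_\alpha$ for each positive root $\alpha$. The main step, Theorem~\ref{thm:tubes}, is an estimate
$$|Y_\alpha|\ \leq\ f_\alpha(\alpha(Z)),\kern1cm\text{with}\quad\int_\RR f_\alpha\ \leq\ C$$
for a constant independent of the vertices. This bounds the measure of suitable coordinate projections of the simplex. By o-minimality, these projections have bounded multiplicity.

To obtain the estimate, we enclose the simplex in a semi-algebraic set by replacing geodesic segments with the \emph{diamonds} of Kapovich--Leeb--Porti~\cite{KLP}. We show that a long semi-algebraic curve in this set contains a long piece that is almost geodesic. If $Y_\alpha$ remained large while $\alpha(Z)$ ran through a long interval, we would find in the limit a line parallel to the flat but outside the corresponding parallel set. This argument is only qualitative; the integrability of $f_\alpha$ then follows from the polynomial growth of semi-algebraic functions.

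The use of semi-algebraic finiteness to bound cohomology classes goes back to M.~Gromov's treatment of characteristic classes of flat bundles~\cite{Gromov}; see also~\cite{BucherFin}.

\section{Complements on symmetric spaces}
\subsection{Background}\label{sec:background}
We refer to~\cite{Eberlein} and~\cite{Helgason} for the facts recalled here. Let $G=\Is(X)^\circ$, identified with its adjoint group in $\mathbf{GL}(\fg)$. Fix $o\in X$, with stabiliser $K$ and Cartan decomposition $\fg=\fk\oplus\fp$. Rescaling the factors of $X$ affects neither the geodesics nor our statements. We therefore use the norm on $\fg$ and the metric on $X$ given by the Killing form.

Let $\fa\se\fp$ be a maximal Abelian subspace and $\fa^+$ a \emph{closed} Weyl chamber. The letter $\alpha$ always denotes a positive root, and $H_\alpha\in\fa$ is its dual vector. Set $\fn=\bigoplus_\alpha\fg_\alpha$, $A=\exp\fa$ and $N=\exp\fn$. Let $N^-$ be the opposite of $N$ and $P$ the minimal parabolic subgroup containing $AN$. Elements of the Weyl group $W$ are represented in $K$.

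\medskip

The Iwasawa decomposition provides a diffeomorphism
$$\Psi:\fa\times\fn\lra X,\kern1cm\Psi(Z,Y)=e^Ze^Yo.$$
We write $Y=\sum_\alpha Y_\alpha$ and $\SN_R=\{\Psi(Z,Y):|Y|\leq R\}$. The group $A$ acts isometrically, by translating $Z$. Therefore, on $\SN_R$, both the norm of $d\Psi$ and the distance from $\Psi(Z,Y)$ to $e^Zo$ are bounded in terms of $R$. Conversely, the points at distance at most a given constant from the flat $Ao$ are contained in some $\SN_R$.

For a subspace $\fs\se\fa$, the \emph{parallel set} $X_\fs$ is the union of all flats parallel to $e^{\fs}o$. It is totally geodesic and splits off $\fs$ as a factor. It is the orbit of $o$ under the centraliser of $\fs$, and the Iwasawa decomposition of this centraliser gives
\begin{equation}\label{eq:parallel}
X_\fs\ =\ \big\{\Psi(Z,Y)\ :\ Y_\alpha=0\ \text{ whenever }\ \alpha|_\fs\neq0\big\}.
\end{equation}
The number $\srk_m(X)$ is the maximum of $\dim X_\fs$ over all $\fs$ of dimension $m$.

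\subsection{Polar coordinates}
Given $x,y\in X$, there are $g\in G$ and a unique $\Delta(x,y)\in\fa^+$ with $x=go$ and $y=ge^{\Delta(x,y)}o$. The map $\Delta(x,\cdot)$ is $1$-Lipschitz.

Let $g(t)\in G$ and $T(t)\in\fa$ be $C^1$ curves such that $g(t)o$ is constant. Then $\kappa=g^{-1}g'$ lies in $\fk$; let $\kappa_\alpha$ be its component in $\fg_\alpha\oplus\fg_{-\alpha}$. Projecting $T'+\mathrm{Ad}(e^{-T})\kappa$ to $\fp$, we see that the speed of $y(t)=g(t)e^{T(t)}o$ is given by
\begin{equation}\label{eq:speed}
|y'|^2\ =\ |T'|^2+\sum_\alpha\sinh^2\!\alpha(T)\,|\kappa_\alpha|^2.
\end{equation}
This holds whether or not $T$ is regular. We call the sum the \emph{angular term}.

\begin{lemma}\label{lemma:radial}
Let $x_n\in X$ and let $\gamma_n:[-2,2]\to X$ be geodesics of constant speeds $v_n\to v<\infty$. Suppose that there is $Q\in\fa$ such that
$$\Delta(x_n,\gamma_n(t))-\Delta(x_n,\gamma_n(0))\ \lra\ tQ\kern1cm\text{uniformly in $t$.}$$
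Then $|Q|=v$.
\end{lemma}

\begin{proof}
The points $y$ for which $\Delta(x_n,y)$ is singular form a set of codimension at least two. After moving $\gamma_n$ by a generic isometry that displaces it by less than $1/n$, we may assume that it avoids this set. Then $T_n(t)=\Delta(x_n,\gamma_n(t))$ is smooth. The Euler--Lagrange equation of~\eqref{eq:speed} in the variable $T$ reads
$$T_n''=\sum_\alpha\coth\alpha(T_n)\,E_\alpha H_\alpha,\kern8mm\text{where}\quad E_\alpha=\sinh^2\!\alpha(T_n)\,|\kappa_\alpha|^2,$$
and we have $\sum_\alpha E_\alpha=v_n^2-|T_n'|^2$. Fix $H_0\in\fa$ with $\alpha(H_0)\geq1$ for all $\alpha$, and set $\varphi_n=\langle H_0,T_n\rangle$. It follows that
\begin{equation}\label{eq:convex}
0\ \leq\ v_n^2-|T_n'|^2\ \leq\ \varphi_n''\kern8mm\text{and}\kern8mm|T_n''|\ \leq\ \big(\max_\alpha|H_\alpha|\big)\,\varphi_n''.
\end{equation}
The convex functions $\varphi_n-\varphi_n(0)$ converge uniformly on $[-2,2]$ to a linear function. Hence $\int_{-1}^1\varphi_n''\to0$. By the second part of~\eqref{eq:convex}, the oscillation of $T_n'$ on $[-1,1]$ tends to zero, so that $T_n'\to Q$ uniformly there. Integrating the first part gives $v^2=|Q|^2$.
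\end{proof}

\subsection{Cones over flats}\label{sec:flats}
In a Euclidean building, an apartment is covered by the sectors that join a given point to its chambers at infinity. We need the following approximate version of this well-known fact.

\begin{lemma}\label{lemma:cone}
There is $C_0=C_0(X)$ with the following property. For every $x\in X$ and every maximal flat $F$, there are $|W|$ maximal flats through $x$ whose $C_0$-neighbourhoods cover $F$.
\end{lemma}

\begin{proof}
We may assume $F=Ao$. By the Iwasawa decomposition, for each $w\in W$ there is a unique flat $F_w(x)$ through $x$ of the form $wuAo$ with $u\in N^-$. One has $aF_w(x)=F_w(ax)$ for $a\in A$. It therefore suffices to bound $\min_wd(o,F_w(x))$ independently of $x$.

Write $x=ke^To$ with $k\in K$ and $T\in\fa^+$. The open sets $wN^-P/P$ cover the compact space $G/P$. Thus $k=wup$ for some $w$, where $u\in N^-$ and $p\in P$ lie in compact sets independent of $x$. Set $x'=wue^To$ and $o'=wuo$. The distance $d(o,o')$ is bounded. So is $d(x,x')=d(e^{-T}pe^To,o)$, because $T\in\fa^+$.

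The ray $t\mapsto wue^{T-tT}o$ starts at $x'$ and passes through $o'$. Write $x=wu_1a_1o$ with $u_1\in N^-$ and $a_1\in A$. Then the ray $t\mapsto wu_1a_1e^{-tT}o$ starts at $x$ and lies in $F_w(x)$. The two rays are asymptotic since $u,u_1\in N^-$. By convexity of the metric, $d(o',F_w(x))\leq d(x,x')$.
\end{proof}

\begin{corollary}\label{cor:flats}
Every geodesic $k$-simplex lies in the $kC_0$-neighbourhood of a union of $|W|^k$ maximal flats.
\end{corollary}

\begin{proof}
This is clear for $k=0$. For the induction step, apply Lemma~\ref{lemma:cone} to $x_k$ and to each flat obtained for the base. Any point $y$ of the base is within $kC_0$ of one of the resulting flats. This flat contains $x_k$, so the same bound holds along the segment $[x_k,y]$ by convexity.
\end{proof}

\section{A semi-algebraic hull}
\subsection{Tameness}
We shall use the following standard facts; see~\cite{BCR} and~\cite{vdD}.
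\begin{itemize}
\item[(a)] Sets defined from semi-algebraic sets by first order formulas are semi-algebraic. Semi-algebraic surjections have semi-algebraic sections.
\item[(b)] In a semi-algebraic family of functions of one variable, the domain of each function is a union of a bounded number of points and of open intervals on which the function is $C^1$ and monotone.
\item[(c)] A semi-algebraic function $\rho:(0,R]\to\RR$ satisfies $|\rho(\delta)|\leq\delta^{-q}$ for some $q$ and all small $\delta$.
\item[(d)] In a family of sets definable in the real exponential field $\RR_{\exp}$, the number of connected components is bounded. This applies in particular to semi-algebraic families.
\end{itemize}
The last point is a consequence of the o-minimality of $\RR_{\exp}$, due to A.~Wilkie~\cite{Wilkie}.

We identify a point $x\in X$ with its Cartan involution $\theta_x\in\mathbf{GL}(\fg)$. Then $G$, $X$ and the action are semi-algebraic. So are $A$, its subset $\exp\fa^+$, the characters $e^Z\mapsto e^{\alpha(Z)}$, and the map $\exp:\fn\to N$, which is polynomial.

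The next lemma is a uniform version of the Newton polygon method.

\begin{lemma}\label{lemma:newton}
Let $\Phi_n:[s_n^-,s_n^+]\to\RR^d$ be maps belonging to a single semi-algebraic family, with $s_n^->0$ and $s_n^+/s_n^-\to\infty$. Suppose that the first $m$ coordinates $a_{n,1},\ldots,a_{n,m}$ of $\Phi_n$ are positive. After passing to a subsequence, there are $s_n>0$, $L_n\to\infty$ and $q_1,\ldots,q_m\in\QQ$ such that $t\mapsto\Phi_n(s_ne^t)$ is defined and $C^1$ on $[-L_n,L_n]$, and
$$\frac{d}{dt}\log a_{n,i}(s_ne^t)\ \lra\ q_i\kern1cm\text{uniformly on $[-L_n,L_n]$.}$$
\end{lemma}

\begin{proof}
We measure the length of intervals in the variable $\log s$. Whenever the domain is covered by a bounded number of intervals, we may restrict to the longest one, and the lengths still tend to infinity. By~(b), we may thus assume that $\Phi_n$ is $C^1$ and that each $s\,a_{n,i}'/a_{n,i}$ is monotone.

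Fix $i$ and write $a=a_{n,i}$. The graph of $a$ lies in the zero set of a non-zero polynomial in $(s,a)$ of bounded degree, having say at most $B$ terms. At each point of the graph, the two terms of largest absolute value differ in absolute value by a factor at most $B$. For a given pair of terms, the set of $s$ where they differ by at most this factor is a union of boundedly many intervals. Restricting again and passing to a subsequence, we find integers $(p,p')\neq(0,0)$ such that $p\log s+p'\log a$ has oscillation at most $2\log B$. Since the lengths tend to infinity, $p'\neq0$. Set $q_i=-p/p'$.

Having done this for each $i$ in turn, we are left with intervals of lengths $4L_n\to\infty$. On them, $\log a_{n,i}-q_i\log s$ has bounded oscillation, and its derivative with respect to $\log s$ is monotone. This derivative is therefore $O(1/L_n)$ on the middle half. Take for $\log s_n$ the midpoint.
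\end{proof}

\subsection{The hull and its curves}
\begin{definition}\label{defi:hull}
Let $\mathbf x=(x_0,\ldots,x_k)\in X^{k+1}$. A \emph{chain} for $\mathbf x$ consists of points $y_0,\ldots,y_k\in X$ with $y_0=x_0$, together with $g_j\in G$ and $T_j,U_j\in\fa^+$ for $1\leq j\leq k$, such that
$$x_j=g_jo,\kern7mm y_{j-1}=g_je^{T_j}o,\kern7mm y_j=g_je^{U_j}o,\kern7mm T_j-U_j\in\fa^+.$$
The \emph{hull} $S(\mathbf x)$ is the set of the end points $y_k$ of all chains.
\end{definition}

\noindent
In other words, $y_j$ lies in the diamond with tips $x_j$ and $y_{j-1}$. Taking for $U_j$ a multiple of $T_j$, we see that $S(\mathbf x)$ contains the geodesic simplex spanned by $\mathbf x$. The hull is $G$-equivariant. In the variables $x_j$, $y_j$, $g_j$, $e^{T_j}$, $e^{U_j}$, all conditions are semi-algebraic.

\smallskip

Consider a sequence of $C^1$ curves $y^n:[-L_n,L_n]\to X$ with $L_n\to\infty$. We call it \emph{asymptotically geodesic} if there is $0\leq v<\infty$ such that
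$$|(y^n)'(t)|\lra v\kern8mm\text{and}\kern8mm d\big(y^n(t),y^n(t')\big)\lra v\,|t-t'|$$
locally uniformly.

\begin{proposition}\label{prop:geodesic}
For each $n$, consider a $C^1$ curve of chains for a fixed tuple $\mathbf x^n$, parametrised by $[-L_n,L_n]$ with $L_n\to\infty$. Suppose that all derivatives $(T_j^n)'$ and $(U_j^n)'$ converge locally uniformly to constants. Then the sequence $y_k^n$ is asymptotically geodesic.
\end{proposition}

\begin{proof}
We prove by induction on $j$ that $y_j^n$ is asymptotically geodesic. For $j=0$, the curves are constant. Assume the statement for $j-1$, with limiting speed $v$. Let $Q$ and $Q'$ be the limits of $(T_j^n)'$ and $(U_j^n)'$.

By the CAT(0) inequality, the uniform distance on $[-2,2]$ between $y_{j-1}^n$ and the geodesic with the same end points tends to zero. We have $\Delta(x_j^n,y_{j-1}^n)=T_j^n$, and $\Delta(x_j^n,\cdot)$ is $1$-Lipschitz. Thus Lemma~\ref{lemma:radial} applies and gives $|Q|=v$. By~\eqref{eq:speed}, the angular term of $y_{j-1}^n=g_j^ne^{T_j^n}o$ tends to zero locally uniformly.

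The curve $y_j^n=g_j^ne^{U_j^n}o$ has the same $\kappa$, and $0\leq\alpha(U_j^n)\leq\alpha(T_j^n)$ for all $\alpha$. Therefore its angular term also tends to zero, and its speed tends to $|Q'|$. On the other hand,
$$d\big(y_j^n(t),y_j^n(t')\big)\ \geq\ |U_j^n(t)-U_j^n(t')|\ \lra\ |Q'|\,|t-t'|.$$
The matching upper bound on the distance follows by integrating the speed.
\end{proof}

\subsection{Profiles}
Fix $k$, a radius $R>0$ and a positive root $\alpha$. For $\mathbf x\in X^{k+1}$, define the \emph{profile} $f_{\mathbf x,\alpha}:\RR\to[0,R]$ by
$$f_{\mathbf x,\alpha}(u)\ =\ \sup\big\{\,|Y_\alpha|\ :\ \Psi(Z,Y)\in S(\mathbf x)\cap\SN_R,\ \ \alpha(Z)=u\,\big\},$$
with $\sup\varnothing=0$. It is measurable, being a semi-algebraic function of $e^u$.

\begin{proposition}\label{prop:profile}
The integral $\int_\RR f_{\mathbf x,\alpha}$ is bounded independently of $\mathbf x$.
\end{proposition}

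\begin{proof}
For $0<\delta\leq R$, consider
$$I(\mathbf x,\delta)\ =\ \big\{\,e^{\alpha(Z)}\ :\ \Psi(Z,Y)\in S(\mathbf x)\cap\SN_R,\ \ |Y_\alpha|\geq\delta\,\big\}\ \se\ (0,\infty).$$
These sets form a semi-algebraic family. By~(d), each is a union of at most $B$ intervals, with $B$ independent of $\mathbf x$ and $\delta$. Let $\rho(\delta)\in[1,\infty]$ be the supremum of $s^+/s^-$ over all $\mathbf x$ and all intervals $[s^-,s^+]\se I(\mathbf x,\delta)$; set $\rho(\delta)=1$ if there are none.

We claim that $\rho(\delta)$ is finite. Otherwise, there are $\mathbf x^n$ and $[s_n^-,s_n^+]\se I(\mathbf x^n,\delta)$ with $s_n^+/s_n^-\to\infty$. By~(a), we can choose, semi-algebraically in $\mathbf x$ and $s\in I(\mathbf x,\delta)$, a chain and a pair $(e^Z,Y)$ with
$$y_k=\Psi(Z,Y),\kern8mm e^{\alpha(Z)}=s,\kern8mm|Y|\leq R,\kern8mm|Y_\alpha|\geq\delta.$$
Apply Lemma~\ref{lemma:newton} to these data. As positive coordinates we take $e^{\beta(T_j)}$, $e^{\beta(U_j)}$ and $e^{\beta(Z)}$, where $\beta$ ranges over the simple roots. In the parameter $t$ given by $s=s_ne^t$, we obtain curves of chains satisfying the hypotheses of Proposition~\ref{prop:geodesic}. Moreover, $(Z^n)'$ converges to some $H\in\fa$, and $\alpha(H)=1$.

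The translated curves
$$t\ \longmapsto\ e^{-Z^n(0)}y_k^n(t)\ =\ \Psi\big(Z^n(t)-Z^n(0),\,Y^n(t)\big)$$
are asymptotically geodesic and remain in a compact set at $t=0$. A subsequence converges to a geodesic $\gamma:\RR\to X$ of the form $\gamma(t)=\Psi(tH,Y(t))$, where $|Y(t)|\leq R$ and $|Y_\alpha(t)|\geq\delta$. Since $\gamma$ stays at bounded distance from the line $t\mapsto e^{tH}o$, it lies in the parallel set $X_{\RR H}$. As $\alpha(H)\neq0$, equation~\eqref{eq:parallel} forces $Y_\alpha(t)=0$. This contradiction proves the claim.

The function $\rho$ is now finite, non-increasing and semi-algebraic. By~(c), its logarithm is integrable on $(0,R]$. If $f_{\mathbf x,\alpha}(u)>\delta$, then $e^u\in I(\mathbf x,\delta)$. The set of such $u$ has therefore measure at most $B\log\rho(\delta)$, and we conclude
$$\int_\RR f_{\mathbf x,\alpha}\ \leq\ B\int_0^R\log\rho(\delta)\,d\delta\ <\ \infty.\qedhere$$
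\end{proof}

\begin{theorem}\label{thm:tubes}
For every $k$ there are constants $R$ and $C$, depending only on $k$ and $X$, with the following property. Every geodesic $k$-simplex is contained in a union of $|W|^k$ sets of the form
$$h\cdot\big\{\Psi(Z,Y)\ :\ |Y|\leq R\ \text{ and }\ |Y_\alpha|\leq f_\alpha(\alpha(Z))\ \text{ for all $\alpha$}\big\},$$
where $h\in G$ and the $f_\alpha:\RR\to[0,R]$ are Borel functions with $\int_\RR f_\alpha\leq C$.
\end{theorem}

\begin{proof}
Choose $R$ such that $\SN_R$ contains the $kC_0$-neighbourhood of $Ao$. By Corollary~\ref{cor:flats}, the simplex spanned by $\mathbf x$ is covered by $|W|^k$ sets $h\SN_R$. For each of them, take $f_\alpha=f_{h^{-1}\mathbf x,\alpha}$ and apply Proposition~\ref{prop:profile}.
\end{proof}

\section{Volume}
We parametrise the geodesic simplex by a map $\sigma:[0,1]^k\to X$, as follows. Let $y_0=x_0$, let $y_j$ be the point at fraction $t_j$ of the segment from $y_{j-1}$ to $x_j$, and set $\sigma(t_1,\ldots,t_k)=y_k$. This map is real analytic, and $\vol(\sigma)$ is the integral of the norm of $\partial_1\sigma\wedge\cdots\wedge\partial_k\sigma$.

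The point $z$ at fraction $t$ from $y$ to $x$ is given by $\theta_z=(\theta_x\theta_y)^t\theta_y$, where $\theta_x\theta_y$ is diagonalisable with positive eigenvalues. Hence the maps $\sigma$, as the vertices vary, form a family definable in $\RR_{\exp}$. The map $\Psi$ is definable as well.

\subsection{The upper bound}
Choose coordinates $\eta_b$ on $\fn$ with respect to an orthonormal basis of root vectors, and let $\alpha_b$ be the root corresponding to the index $b$. For each set $J$ of indices, let $d_J$ be the dimension of the span of $\{\alpha_b:b\in J\}$. Fix a basis $\ell^J_1,\ldots,\ell^J_r$ of $\fa^*$ whose first $d_J$ elements are of the form $\ell^J_i=\alpha_{b(i)}$ with $b(i)\in J$. For $I\se\{1,\ldots,r\}$ with $|I|+|J|=k$, define the linear map
$$\pi_{I,J}:\fa\times\fn\lra\RR^k,\kern1cm\pi_{I,J}(Z,Y)=\Big((\ell_i^J(Z))_{i\in I},\ (\eta_b(Y))_{b\in J}\Big).$$
As $I$ and $J$ vary, the pull-backs of the volume form of $\RR^k$ form a basis of $\Lambda^k(\fa\oplus\fn)^*$.

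\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Below, $C$ denotes constants depending only on $X$. Let $\sigma$ be a geodesic $k$-simplex whose vertices are at mutual distance at most $D$, with $D\geq1$. It suffices to bound the volume of $\sigma|_\Omega$, where $\Omega\se(0,1)^k$ is the pre-image of one of the sets of Theorem~\ref{thm:tubes}. We may assume $h=1$.

Set $\tau_{I,J}=\pi_{I,J}\circ\Psi^{-1}\circ\sigma$. Since $d\Psi$ is bounded on $\SN_R$, we have
$$\vol(\sigma|_\Omega)\ \leq\ C\sum_{I,J}\int_\Omega|\det d\tau_{I,J}|.$$
A point of $(0,1)^k$ where $\det d\tau_{I,J}\neq0$ is isolated in its fibre. By~(d), each fibre contains at most $C$ such points, whatever the vertices. The area formula yields
\begin{equation}\label{eq:area}
\int_\Omega|\det d\tau_{I,J}|\ \leq\ C\cdot\mathrm{Leb}\big(\tau_{I,J}(\Omega)\big).
\end{equation}

We now enclose $\tau_{I,J}(\Omega)$ in a product set.
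\begin{itemize}
\item For $i\in I$ with $i\leq d_J$, the pair $(\ell_i^J,\eta_{b(i)})$ lies in the plane region $\{(u,\eta):|\eta|\leq f_{\alpha_{b(i)}}(u)\}$, whose area is at most $C$. Distinct $i$ have distinct $b(i)$.
\item All remaining coordinates $\eta_b$ lie in $[-R,R]$.
\item For $i\in I$ with $i>d_J$, the coordinate $\ell_i^J$ lies in an interval of length $CD$. Indeed, the simplex is contained in a ball of radius $D$, and $\Psi(Z,Y)$ is at bounded distance from $e^Zo$.
\end{itemize}
Thus the right hand side of~\eqref{eq:area} is at most $CD^m$, where $m$ is the number of $i\in I$ with $i>d_J$.

It remains to check that $m\leq e(k)$. Clearly $m\leq\min(k,r)$. Let $\fs\se\fa$ be the common kernel of the $\alpha_b$ with $b\in J$, so that $\dim\fs=r-d_J\geq m$. By~\eqref{eq:parallel},
$$k\ =\ |I|+|J|\ \leq\ r+|J|\ \leq\ \dim X_\fs\ \leq\ \srk_m(X).\qedhere$$
\end{proof}

\subsection{The lower bound}
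\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Let $m=e(k)$ and choose a totally geodesic subspace $\RR^m\times Y$ of dimension at least $k$. At some point $p$, choose tangent vectors $v_0,\ldots,v_k$ whose affine span is a $k$-dimensional linear subspace containing $\RR^m$. Let $\sigma$ be the geodesic simplex with vertices $\exp_p(\varepsilon v_i)$. As $\varepsilon\to0$, the map $\varepsilon^{-1}\exp_p^{-1}\circ\,\sigma$ converges in $C^1$ to the corresponding parametrised affine simplex. We can therefore fix $\varepsilon$ such that the vertices are at mutual distance at most one, and such that the component $\xi$ of $\partial_1\sigma\wedge\cdots\wedge\partial_k\sigma$ in $\Lambda^m\RR^m\otimes\Lambda^{k-m}TY$ is not identically zero.

The dilation of the factor $\RR^m$ by $D\geq1$ sends constant speed geodesics to constant speed geodesics. It thus sends $\sigma$ to a geodesic simplex whose vertices are at mutual distance at most $D$. Since it multiplies $\xi$ by $D^m$, we obtain $V_k(D)\geq D^m\int|\xi|$.
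\end{proof}

\section{Bounded classes}
\subsection{Arbitrary quotients}
We use the following consequence of Gromov's smoothing inequality~\cite[\S2.4--2.5]{Gromov}. On a complete Riemannian manifold with Ricci curvature bounded below, every bounded class is represented by a bounded closed form, and $\|z\|_1\leq C\vol(z)$ for every homology class $z$. The constant depends only on the dimension and on the curvature bound.

\begin{proof}[Proof of Corollary~\ref{cor:norms}]
Gromov's result gives one half of each assertion. For the other half we use the straightening argument of~\cite{Thurston} and~\cite{Gromov}. Given a singular simplex $\sigma$ in $M$, lift it to $X$, take the geodesic simplex with the same ordered vertices, and project it to a Lipschitz simplex $\mathrm{str}(\sigma)$ in $M$. This defines a chain map. It is chain homotopic to the identity by geodesic homotopies, which preserve Lipschitz chains.

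For $k>\srk(X)$, Theorem~\ref{thm:main} provides $C$ with $\vol(\mathrm{str}(\sigma))\leq C$ for all $k$-simplices $\sigma$. Hence $\vol(z)\leq C\|z\|_1$. If $\omega$ is a bounded closed $k$-form, then $\sigma\mapsto\int_{\mathrm{str}(\sigma)}\omega$ is a bounded cocycle representing the class of $\omega$.
\end{proof}

\begin{example}\label{ex:sharp}
Write a parallel set of dimension $\srk(X)$ as $X'=\RR^m\times Y$, where $m\geq1$ and $Y$ has no Euclidean factor. The subgroup of $G$ generated by the transvections of $Y$ is linear and semi-simple. It contains therefore a torsion-free cocompact lattice $\Lambda$. Let $\Gamma=\ZZ^m\times\Lambda$, and let $z$ be the class of the closed submanifold $\Gamma\backslash X'$ of $M=\Gamma\backslash X$. Because of the torus factor, $\|z\|_1=0$. On the other hand, the nearest point retraction $M\to\Gamma\backslash X'$ is $1$-Lipschitz. The pull-back of the volume form is thus a bounded closed form which does not vanish on $z$. It follows that $\vol(z)>0$ and that the class of this form is not bounded.
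\end{example}

\subsection{Lattices}
We recall Gromov's vanishing theorem~\cite[\S3.1]{Gromov}. Call an open subset of a manifold \emph{amenable} if the fundamental group of each of its components has amenable image in that of the manifold. If a manifold has a cover of multiplicity at most $m$ by amenable open sets, then all its bounded classes of degree at least $m$ are zero.

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
A compactly supported form is bounded. Hence interior classes are bounded by Corollary~\ref{cor:norms}.

For the converse, we may replace $M$ by a finite cover. Indeed, bounded classes pull back to bounded classes, and a class whose pull-back is interior is interior by transfer. The manifold $M$ is the interior of a compact manifold $\overline M$, and a class is interior if and only if it restricts to zero on $\partial\overline M$. It suffices therefore to show that $\partial\overline M$ carries no non-zero bounded class of degree $k$.

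If $r=1$, the boundary components have virtually nilpotent fundamental groups and the assertion follows. Assume $r\geq2$. By Margulis' arithmeticity theorem~\cite{Margulis}, we may assume that $\Gamma$ is a neat arithmetic subgroup of a semi-simple $\QQ$-group. We take for $\overline M$ the Borel--Serre compactification~\cite{BS}. Its boundary is a finite union of strata, indexed by the $\Gamma$-conjugacy classes of proper parabolic $\QQ$-subgroups $\mathbf Q$. Each stratum fibres over a manifold covered by the boundary symmetric space $X_{\mathbf Q}$, and the fibres are compact nilmanifolds. Collapsing these fibres gives a continuous map
$$q:\partial\overline M\lra B$$
onto a compact metrisable space, the boundary of the reductive Borel--Serre compactification; see~\cite{Zucker} and~\cite{BJ}.

The symmetric space of a Levi factor of $\mathbf Q$ is totally geodesic in $X$ and has the form $\RR^m\times X_{\mathbf Q}$ with $m\geq1$. Thus $\dim X_{\mathbf Q}\leq\srk(X)-1$. Consequently, $B$ is a countable union of compact sets of covering dimension at most $\srk(X)-1$, and $B$ itself satisfies this bound.

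Each fibre of $q$ has a neighbourhood that can be deformed into the fibre within $\partial\overline M$. Such a neighbourhood is amenable. Since $q$ is a closed map, $B$ has an open cover whose pre-image consists of amenable sets. We refine it to a cover of multiplicity at most $\srk(X)$. The vanishing theorem now applies to $\partial\overline M$, and the first assertion is proved.

By Hahn--Banach duality~\cite[\S1.1]{Gromov}, one has $\|z\|_1=0$ if and only if all bounded classes vanish on $z$. The annihilator of the kernel of $\hh^k(\overline M)\to\hh^k(\partial\overline M)$ is the image of $\hh_k(\partial\overline M)$. This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ranktwo}]
For the three split groups of rank two, the largest parallel sets of lines are of the form $\RR\times\HH^2$. For $(\HH^2)^r$, they are of the form $\RR\times(\HH^2)^{r-1}$. In all cases $\srk(X)=2r-1$, so that Theorem~\ref{thm:lattice} covers the degrees $k\geq2r$.

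For $k<2r$, Monod's theorem~\cite[Corollaries~1.4 and~4.8]{Monod} states that the restriction map from the continuous bounded cohomology of $G$ to $\hb^k(\Gamma)$ is an isomorphism. By the van~Est isomorphism, every bounded class of such a degree is therefore invariant.

It remains to see that the invariant classes of degree $0<k<2r$ are bounded. For $\SL_3(\RR)$ and $\mathbf G_2$ there are no non-zero invariant forms in these degrees. For $\SP_4(\RR)$ there are only the multiples of the K\"ahler form, whose class is bounded by Domic--Toledo~\cite{DT}. For $(\HH^2)^r$, the invariant forms are polynomials in the area forms of the factors. The area classes are bounded, and so are their products.
\end{proof}

\section{Further considerations}
\subsection{The remaining degrees}
Theorem~\ref{thm:lattice} cannot be extended to degree $\srk(X)$. Indeed, some congruence subgroups of $\SL_3(\ZZ)$ have non-zero cuspidal, hence interior, cohomology in degree three~\cite{AGG}. These classes are not bounded, by~\cite{Monod}. For a general lattice, we have not determined the bounded classes in the degrees $2r\leq k\leq\srk(X)$. In that range, Theorem~\ref{thm:main} shows only that an interior class is represented by a homogeneous cocycle on $\Gamma^{k+1}$ whose growth is at most $D^{e(k)}$, where $D$ is the diameter of the corresponding tuple of orbit points.

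\subsection{Constants}
The proof of Proposition~\ref{prop:profile} is by contradiction, and we have no explicit value for the constant of Theorem~\ref{thm:main}. In real hyperbolic space, the supremum of the volume is attained by the regular ideal simplex~\cite{HM}. We do not know the extremal configurations in any irreducible space of higher rank.

\begin{thebibliography}{99}
\bibitem{AGG} A.~Ash, D.~Grayson and P.~Green, \emph{Computations of cuspidal cohomology of congruence subgroups of $SL(3,\ZZ)$}, J. Number Theory \textbf{19} (1984), 412--436.
\bibitem{BCG} G.~Besson, G.~Courtois and S.~Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995), 731--799.
\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.
\bibitem{BJ} A.~Borel and L.~Ji, \emph{Compactifications of symmetric and locally symmetric spaces}, Birkh\"auser, 2006.
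\bibitem{BS} A.~Borel and J.-P.~Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. \textbf{48} (1973), 436--491.
\bibitem{BucherFin} M.~Bucher-Karlsson, \emph{Finiteness properties of characteristic classes of flat bundles}, Enseign. Math. \textbf{53} (2007), 33--66.
\bibitem{BucherSL3} M.~Bucher-Karlsson, \emph{Simplicial volume of locally symmetric spaces covered by $SL_3\RR/SO(3)$}, Geom. Dedicata \textbf{125} (2007), 203--224.
\bibitem{CF} C.~Connell and B.~Farb, \emph{The degree theorem in higher rank}, J. Differential Geom. \textbf{65} (2003), 19--59.
\bibitem{CW} C.~Connell and S.~Wang, \emph{Homological norms on nonpositively curved manifolds}, Comment. Math. Helv. \textbf{97} (2022), 801--825.
\bibitem{DT} A.~Domic and D.~Toledo, \emph{The Gromov norm of the Kaehler class of symmetric domains}, Math. Ann. \textbf{276} (1987), 425--432.
\bibitem{vdD} L.~van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.
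\bibitem{Dupont} J.~L.~Dupont, \emph{Bounds for characteristic numbers of flat bundles}, Algebraic topology, Aarhus 1978, Lecture Notes in Math. \textbf{763}, Springer, 1979, 109--119.
\bibitem{Eberlein} P.~Eberlein, \emph{Geometry of nonpositively curved manifolds}, University of Chicago Press, 1996.
\bibitem{Gromov} M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES \textbf{56} (1982), 5--99.
\bibitem{HM} U.~Haagerup and H.~J.~Munkholm, \emph{Simplices of maximal volume in hyperbolic $n$-space}, Acta Math. \textbf{147} (1981), 1--11.
\bibitem{Helgason} S.~Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.
\bibitem{IY} H.~Inoue and K.~Yano, \emph{The Gromov invariant of negatively curved manifolds}, Topology \textbf{21} (1982), 83--89.
\bibitem{KLP} M.~Kapovich, B.~Leeb and J.~Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and euclidean buildings}, Geom. Topol. \textbf{22} (2018), 3827--3923.
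\bibitem{LS} J.-F.~Lafont and B.~Schmidt, \emph{Simplicial volume of closed locally symmetric spaces of non-compact type}, Acta Math. \textbf{197} (2006), 129--143.
\bibitem{LW} J.-F.~Lafont and S.~Wang, \emph{Barycentric straightening and bounded cohomology}, J. Eur. Math. Soc. \textbf{21} (2019), 381--403.
\bibitem{Margulis} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem{Monod} N.~Monod, \emph{On the bounded cohomology of semi-simple groups, $S$-arithmetic groups and products}, J. Reine Angew. Math. \textbf{640} (2010), 167--202.
\bibitem{Savage} R.~P.~Savage, \emph{The space of positive definite matrices and Gromov's invariant}, Trans. Amer. Math. Soc. \textbf{274} (1982), 239--263.
\bibitem{Thurston} W.~P.~Thurston, \emph{The geometry and topology of three-manifolds}, lecture notes, Princeton, 1979.
\bibitem{Wang} S.~Wang, \emph{On splitting rank of non-compact type symmetric spaces and bounded cohomology}, J. Topol. Anal. \textbf{12} (2020), 465--489.
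\bibitem{Wilkie} A.~J.~Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. \textbf{9} (1996), 1051--1094.
\bibitem{Zucker} S.~Zucker, \emph{$L_2$ cohomology of warped products and arithmetic groups}, Invent. Math. \textbf{70} (1982), 169--218.
\end{thebibliography}

\end{document}
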